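\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Polygonal rotation sets]{Bounded mean motion on the two-torus and the classification of polygonal rotation sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which convex polygons with non-empty interior are rotation sets of homeomorphisms of the two-torus. They are exactly the polygons in which every edge has a rational endpoint or lies on a rational line. The answer is the same for $C^1$ diffeomorphisms and for area-preserving homeomorphisms. Necessity comes from a rigidity property of orbits with bounded mean motion, which restricts non-polygonal rotation sets as well. As a consequence, polygons with irrational vertices do occur, almost every polygon does not occur, and almost every polygon with at least seven vertices has no affine image that occurs.
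\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{From bounded mean motion to polygons}

Every real number is the Poincar\'e rotation number of some circle homeomorphism. The corresponding question in dimension two, namely which values the rotation invariant can take, is a basic problem of rotation theory.

Let $f$ be a homeomorphism of $\T^2=\R^2/\Z^2$ isotopic to the identity, and let $F:\R^2\to\R^2$ be a lift. In 1989, Misiurewicz and Ziemian \cite{MZ89} defined the \emph{rotation set}
\[
\rho(F)=\Bigl\{\lim_{i\to\infty}\frac{F^{n_i}(z_i)-z_i}{n_i}:\ z_i\in\R^2,\ n_i\to\infty\Bigr\}
\]
and proved that it is compact and convex. The \emph{realization problem} asks which compact convex sets arise in this way. All points do. Segments are the subject of the Franks--Misiurewicz conjecture \cite{FM90}; see \cite{LCT18,KPS}, where an unpublished counterexample of Avila is also reported. Here we consider sets with non-empty interior. Throughout, a \emph{polygon} is convex and has non-empty interior.

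In 1992, Kwapisz \cite{Kw92} proved that every polygon with rational vertices is a rotation set. Passeggi \cite{Pa14} later showed that the rotation set of a generic homeomorphism is the convex hull of finitely many rational points. Examples with infinitely many extreme points were found by Kwapisz \cite{Kw95} and by Boyland, de Carvalho and Hall \cite{BCH16}. The first obstruction is due to Le Calvez and Tal \cite[Theorem C]{LCT18}: the boundary of a rotation set contains no segment of irrational slope with a rational point in its relative interior. None of these results decides whether a triangle in general position is a rotation set. We are also not aware of an earlier polygonal rotation set with an irrational vertex.

We solve the realization problem for polygons. A point of $\R^2$ is \emph{rational} if it belongs to $\Q^2$, and \emph{irrational} otherwise. A line is \emph{rational} if it has an equation with integer coefficients or, equivalently, contains two rational points.

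\begin{maintheorem}\label{thm:main}
For a polygon $P\subset\R^2$, the following are equivalent.
\begin{enumerate}
\item[(i)] $P$ is the rotation set of a homeomorphism of $\T^2$.
\item[(ii)] $P$ is the rotation set of a $C^1$ diffeomorphism of $\T^2$.
\item[(iii)] $P$ is the rotation set of an area-preserving homeomorphism of $\T^2$.
\item[(iv)] Every edge of $P$ has a rational endpoint or lies on a rational line.
\end{enumerate}
\end{maintheorem}

For example, every triangle with two rational vertices is a rotation set, wherever the third vertex lies. A triangle with no rational vertex never is.

The necessity of (iv) is a special case of an obstruction for arbitrary convex sets. An \emph{edge} of a convex set is a maximal non-degenerate segment in its boundary. A \emph{corner} is a boundary point with more than one supporting line.

\begin{maintheorem}\label{thm:edge}
Suppose that $\rho(F)$ has non-empty interior, and let $[\omega,\omega']$ be an edge of $\rho(F)$ that does not lie on a rational line. If $\omega$ is an irrational corner, then $\omega'$ is rational.
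\end{maintheorem}

The mechanism behind Theorem \ref{thm:edge} is a bound on deviations.

\begin{definition}
The orbit of $z\in\R^2$ has \emph{bounded mean motion with vector $\omega$} if $\sup_{n\ge0}|F^n(z)-z-n\omega|<\infty$.
\end{definition}

For pseudo-rotations, that is, when $\rho(F)$ is a point, uniform bounds of this kind have strong consequences. J\"ager \cite{Ja09} used them to construct semi-conjugacies to translations, and Wang and Zhang \cite{WZ18} used them to prove rigidity. Recently Chang, Wang and Zhou \cite{CWZ26} obtained quantitative rigidity under a power bound on the deviations. Our starting point was their theme that a deviation bound, combined with plane topology, is very restrictive. We apply it to maps that are not pseudo-rotations, and we need the two-dimensional bound along one orbit only.

\begin{maintheorem}\label{thm:bmm}
Let $\lambda(z)=\langle z,v\rangle$ with $|v|=1$, and suppose that for some $\beta\in\R$ and $C\ge0$,
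\begin{equation}\label{eq:dev}
\lambda(F^n(z)-z)\le n\beta+C\qquad\text{for all }z\in\R^2,\ n\ge0 .
\end{equation}
Assume that the line $L=\{\lambda=\beta\}$ is not rational, and that some orbit has bounded mean motion with an irrational vector $\omega\in L$. If an ergodic measure has rotation vector $\omega'\in L\setminus\{\omega\}$, then $\omega'$ is rational.
\end{maintheorem}

Here is the idea. The bound \eqref{eq:dev} gives a height function $h$, which measures position across $L$. An orbit with vector $\omega$ passes an orbit with vector $\omega'$ once, and the side on which it passes is decided by their heights. Bounded mean motion gives a closed set $M$ of orbits with vector $\omega$ on which $h$ takes every real value. On $M$, the side of passage is locally constant. Each typical orbit with vector $\omega'$ therefore cuts $M$ into two open and closed parts, exactly at its own height. Only countably many such cuts exist, and recurrence then forces $\omega'$ to be rational.

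The height function is built from unions of iterated half-planes, as in J\"ager's construction \cite{Ja09}. Winding arguments that compare two rotation vectors were used by Koropecki, Passeggi and Sambarino \cite{KPS} for extensions of irrational rotations.

For the converse we attach to each edge a foliation of $\T^3$ with a very thin invariant lamination. Each vertex is realized on the intersection of two laminations or on a closed orbit, and general position makes these sets disjoint. The use of Denjoy maps to produce an irrational extreme point goes back to Kwapisz \cite{Kw95}. The area-preserving version borrows Sullivan's idea \cite{Su76} of building invariant volumes from closed curves tangent to a cone field.

\begin{remark}
Avila's example is a rotation segment without rational points, so the assumption on the interior in Theorem \ref{thm:edge} is needed. We do not obtain a criterion for arbitrary convex sets. We also do not know whether $C^1$ can be replaced by $C^\infty$ in Theorem \ref{thm:main}.
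\end{remark}

\subsection{From polygons to forbidden shapes}

The obstruction of Le Calvez and Tal concerns sets in special position with respect to $\Z^2$, and it disappears after almost every translation. Theorem \ref{thm:main} shows that for polygons it is realizability that is exceptional. It also shows that some shapes are forbidden in every position. We regard the set of $n$-gons as an open subset of $\R^{2n}$, with Lebesgue measure.

\begin{maincorollary}\label{cor:shapes}
\begin{enumerate}
\item[(a)] For every polygon $P$, the set of $u\in\R^2$ such that $P+u$ is a rotation set lies in a countable union of lines.
\item[(b)] Every polygon with at most six vertices has an image under an invertible affine map that is a rotation set.
\item[(c)] For $n\ge7$, almost every $n$-gon has no such image.
\end{enumerate}
\end{maincorollary}

\subsection*{Organization}
Section \ref{sec:pre} collects the results we quote and deduces Corollary \ref{cor:shapes} from Theorem \ref{thm:main}. In Section \ref{sec:bmm} we prove the key Lemma \ref{lem:link}, and then Theorems \ref{thm:bmm} and \ref{thm:edge}. Section \ref{sec:poly} contains the constructions and completes the proof of Theorem \ref{thm:main}. The appendix provides the Denjoy maps that we use.

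\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
We write $a\ll b$ if $a\le Cb$ for a constant $C$ independent of the variables under discussion, and $a\asymp b$ if $a\ll b\ll a$. The open $r$-neighborhood of a set $S$ is $N_r(S)$, and $B(z,r)=N_r(\{z\})$. Periodic sets and functions on $\R^d$ are identified with sets and functions on $\T^d$. A measure on $\T^2$ is identified with its periodic lift.

We fix an isotopy $(F_t)_{t\in[0,1]}$ from $\id$ to $F$, through homeomorphisms commuting with $\Z^2$. We extend it to $t\in\R$ by $F_{t+1}=F_t\circ F$.

\subsection{Rotation vectors of measures}
The rotation vector of an $f$-invariant probability measure $\mu$ is $\rho(\mu)=\int_{\T^2}(F-\id)\,d\mu$. We say that a point $z$ \emph{has vector $\omega$} if $(F^n(z)-z)/n\to\omega$ both as $n\to+\infty$ and as $n\to-\infty$. We use three standard facts (see \cite{MZ89}).
\begin{itemize}
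\item If $\mu$ is ergodic, then $\mu$-almost every point has vector $\rho(\mu)$.
\item Every extreme point of $\rho(F)$ is the rotation vector of an ergodic measure.
\item $\rho(F)$ is unchanged under conjugacy by a lift of a torus homeomorphism isotopic to the identity.
\end{itemize}

\subsection{Deviation property}
The only deep result we quote is the following theorem of Le Calvez and Tal. For $C^{1+\eps}$ diffeomorphisms it is due to Addas-Zanata \cite{AZ15}.

\begin{theorem}[{\cite[Theorem D]{LCT18}}]\label{thm:lct}
If $\rho(F)$ has non-empty interior, there is $C\ge0$ such that $\dist(F^n(z)-z,\,n\rho(F))\le C$ for all $z\in\R^2$ and $n\ge1$.
\end{theorem}

In that case \eqref{eq:dev} holds for every supporting line $\{\lambda=\beta\}$ of $\rho(F)$, with the sign chosen so that $\lambda\le\beta$ on $\rho(F)$.

We also use the Gottschalk--Hedlund theorem \cite{GH55}: over a minimal homeomorphism $f$ of a compact metric space, a continuous function with bounded Birkhoff sums is of the form $u-u\circ f$ with $u$ continuous.

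\subsection{Counting polygons}

\begin{proof}[Proof of Corollary \ref{cor:shapes} from Theorem \ref{thm:main}]
If a polygon is a rotation set, then the line through each of its edges contains a rational point. Applied to one edge of $P+u$, this gives (a).

A polygon with at most six vertices has three vertices such that every edge ends at one of them. An invertible affine map sends these three to rational points. This gives (b).

An $n$-gon depends smoothly on the lines through its edges, and the lines through a given point form a one-parameter family. Hence the $n$-gons that are rotation sets lie in countably many smooth $n$-parameter families. Their affine images lie in countably many smooth $(n+6)$-parameter families. These form a null set when $n+6<2n$, which gives (c).
\end{proof}

\section{Results on bounded mean motion}\label{sec:bmm}

In this section we assume \eqref{eq:dev} and write $L=\{\lambda=\beta\}$. We begin with the height function.

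\begin{lemma}\label{lem:height}
There is an increasing family $(U_c)_{c\in\R}$ of connected, simply connected open subsets of $\R^2$ such that, for all $m\in\Z^2$,
\begin{gather*}
\{\lambda<c\}\subset U_c\subset\{\lambda<c+C\},\\
F(U_c)\subset U_{c+\beta},\qquad U_c+m=U_{c+\lambda(m)} .
\end{gather*}
The function $h(z)=\inf\{c:z\in U_c\}$ is upper semicontinuous and satisfies
\begin{equation}\label{eq:h}
\lambda-C\le h\le\lambda,\qquad h\circ F\le h+\beta,\qquad h(z+m)=h(z)+\lambda(m).
\end{equation}
If $\mu$ is invariant and $\rho(\mu)\in L$, then $h\circ F=h+\beta$ holds $\mu$-almost everywhere.
\end{lemma}

\begin{proof}
Put $U^0_c=\bigcup_{n\ge0}F^n(\{\lambda<c-n\beta\})$. Each set in this union is open and connected. It meets $\{\lambda<c\}$, because $F^n-\id$ is bounded. So $U_c^0$ is open and connected. The family $(U^0_c)$ is increasing and has the displayed properties, by \eqref{eq:dev}.

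Now fill in the holes. In the sphere $\R^2\cup\{\infty\}$, let $U_c$ be the complement of the component of $(\R^2\cup\{\infty\})\setminus U_c^0$ that contains $\infty$. Then $U_c$ is open, connected and simply connected. Filling preserves inclusions, commutes with homeomorphisms of the plane and leaves open half-planes unchanged. Hence the displayed properties persist, and they give \eqref{eq:h}. The set $\{h<c\}=\bigcup_{c'<c}U_{c'}$ is open, so $h$ is upper semicontinuous.

Finally, $h-\lambda$ is bounded and periodic. Therefore the non-negative periodic function $h+\beta-h\circ F$ has $\mu$-integral $\beta-\lambda(\rho(\mu))=0$.
\end{proof}

The sets $U_c$ may be very complicated. To control them along orbits, for $\eps>0$ we let $R_\eps(z)$ be the infimum of all $R>0$ with the following property:
\begin{quote}
for some $c<h(z)+\eps$, a path in $U_c\cap B(z,R)$ joins $z$ to the half-plane $\{\lambda<c\}$.
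\end{quote}
The function $R_\eps$ is finite and periodic. It is Borel, since $c$ may be taken rational and, for fixed $c$ and $R$, the existence of the path is an open condition on $z$.

We call $z$ \emph{regular} if $h(F^n(z))=h(z)+n\beta$ for all $n\in\Z$ and, for every $\eps>0$,
\[
\liminf_{n\to+\infty}R_\eps(F^n(z))<\infty,\qquad \liminf_{n\to-\infty}R_\eps(F^n(z))<\infty .
\]
It suffices to check this for rational $\eps$. By Lemma \ref{lem:height} and Poincar\'e recurrence, if $\mu$ is invariant and $\rho(\mu)\in L$, then $\mu$-almost every point is regular.

We measure arguments of non-zero vectors from the direction $v$. Suppose that $p$ and $q$ have distinct vectors $\omega_p,\omega_q\in L$. Then
\[
F_t(p)-F_t(q)=t(\omega_p-\omega_q)+o(|t|)\qquad(t\to\pm\infty).
\]
So a continuous determination $\vartheta(t)$ of $\arg(F_t(p)-F_t(q))$ has limits at both ends. We define the \emph{linking angle}
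\[
\ell(p,q)=\vartheta(+\infty)-\vartheta(-\infty)\in\pi+2\pi\Z .
\]
Note that $\ell(p,q)=\ell(q,p)$. The key lemma says that the heights determine this angle.

\begin{lemma}\label{lem:link}
Let $p,q$ be regular points with distinct vectors $\omega_p,\omega_q\in L$. Let $\phi\in\{\pi/2,-\pi/2\}$ be the argument of $\omega_p-\omega_q$. If $h(q)<h(p)$, then $\ell(p,q)=2\phi$.
\end{lemma}

\begin{proof}
Let $x,y$ be any points with $h(y)<h(x)$, and choose $c\in(h(y),h(x))$. Then $y\in U_c$ and $x\notin U_c$. Since $U_c$ is simply connected, $y'\mapsto\arg(x-y')$ has a continuous determination on $U_c$. As $\lambda(x)\ge h(x)>c$, exactly one determination takes values in $(-\pi/2,\pi/2)$ on the half-plane $\{\lambda<c\}$. Denote it by $\Theta(x,\cdot)$. The value $\Theta(x,y)$ does not depend on $c$.

Let $\delta(x,y)$ be the variation of $\arg(F_t(x)-F_t(y))$ over $t\in[0,1]$. We claim that if $h(F(x))=h(x)+\beta$, then
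\begin{equation}\label{eq:cocycle}
\Theta(F(x),F(y))=\Theta(x,y)+\delta(x,y).
\end{equation}
Fix $x$ and $c$, and let $y$ vary in $U_c$. Then $F(y)\in U_{c+\beta}$ and $F(x)\notin U_{c+\beta}$. So both sides of \eqref{eq:cocycle} are continuous determinations of $\arg(F(x)-F(y))$ on the connected set $U_c$, and their difference is constant. For $y=x-sv$ with $s\to+\infty$, all three terms tend to $0$, because $F_t-\id$ is bounded for $t\in[0,1]$. This proves the claim.

By regularity and \eqref{eq:cocycle}, we can choose the determination $\vartheta$ so that
\[
\vartheta(n)=\Theta(F^n(p),F^n(q))\qquad\text{for all }n\in\Z .
\]
Take $0<\eps<h(p)-h(q)$. There is $R$ such that $R_\eps(F^n(q))<R$ for infinitely many positive and infinitely many negative $n$. For such $n$ there are a number
\[
c<h(F^n(q))+\eps<h(F^n(p))
\]
and a path in $U_c\cap B(F^n(q),R)$ from $F^n(q)$ to a point $y_n$ with $\lambda(y_n)<c$. By the normalization, $|\Theta(F^n(p),y_n)|<\pi/2$. Since $|F^n(p)-F^n(q)|\to\infty$, the variation of $\Theta(F^n(p),\cdot)$ along this path tends to $0$. Hence $|\vartheta(\pm\infty)|\le\pi/2$.

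On the other hand, $\vartheta(\pm\infty)\equiv\pm\phi$ modulo $2\pi$. It follows that $\vartheta(\pm\infty)=\pm\phi$, and so $\ell(p,q)=2\phi$.
\end{proof}

\subsection{One orbit with bounded mean motion}

We now assume all the hypotheses of Theorem \ref{thm:bmm}.

\begin{lemma}\label{lem:M}
There is a closed set $M\subset\R^2$, invariant under $F$ and $\Z^2$, with the following properties.
\begin{enumerate}
\item[(a)] $|F_t(z)-z-t\omega|$ is bounded on $M\times\R$.
\item[(b)] The restriction $h|_M$ is continuous, and every point of $M$ is regular.
\item[(c)] Put $M_N=M\cap\overline{B(0,N)}$. Every bounded interval is contained in $h(M_N)$ for some $N\in\mathbb{N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Project the given orbit to $\T^2$, take a minimal set in the closure of its forward orbit, and let $M$ be the preimage of this set in $\R^2$. The Birkhoff sums of $F-\id-\omega$ are bounded on $M$. By the Gottschalk--Hedlund theorem, there is a continuous map $H:M\to\R^2$ such that $H-\id$ is periodic and $H\circ F=H+\omega$. This gives (a).

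The function $u=h-\lambda\circ H$ on the minimal set is upper semicontinuous and satisfies $u\circ f\le u$. The set where it attains its maximum is non-empty, closed and mapped into itself by $f^{-1}$. By minimality, $u$ is constant. Thus
\begin{equation}\label{eq:hH}
h=\lambda\circ H+\text{const}\qquad\text{on }M .
\end{equation}
So $h|_M$ is continuous, and $h\circ F=h+\beta$ on $M$. Given $z\in M$, a number $c$ and a path as in the definition of $R_\eps(z)$ also serve all nearby points of $M$, after adding a short segment. By compactness, $R_\eps$ is bounded on $M$. This proves (b).

The map $H$ is proper, so $H(M)$ is closed. It therefore contains a coset of the closure $G$ of $\Z^2+\Z\omega$. As $\omega$ is irrational, $G$ is not discrete, and so it contains a line through $0$. We claim that $G$ contains a line not parallel to $L$. This is clear if $G=\R^2$. Otherwise there is $k\in\Z^2\setminus\{0\}$ with $\langle k,G\rangle\subset\Z$, and the line in $G$ is $k^\perp$. If it were parallel to $L$, then $L=\{z:\langle k,z\rangle=\langle k,\omega\rangle\}$ would be rational. This proves the claim. Property (c) follows from the claim, \eqref{eq:hH} and the properness of $H$.
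\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bmm}]
Let $\mu$ be ergodic with $\rho(\mu)=\omega'\in L\setminus\{\omega\}$. Let $W$ be the set of regular points with vector $\omega'$. It is a periodic Borel set of full $\mu$-measure. Orient the plane so that $\arg(\omega-\omega')=\pi/2$. For $z\in M$ and $w\in W$, Lemma \ref{lem:link}, applied to $(z,w)$ or to $(w,z)$, gives
\begin{equation}\label{eq:order}
\ell(z,w)=\begin{cases}\ \ \pi&\text{if }h(z)>h(w),\\ -\pi&\text{if }h(z)<h(w).\end{cases}
\end{equation}

Fix $w\in W$ and $N\in\mathbb{N}$. By Lemma \ref{lem:M}(a), there is $T>0$ such that for all $z\in M_N$ the quantity $\langle F_t(z)-F_t(w),\omega-\omega'\rangle$ is positive for $t\ge T$ and negative for $t\le -T$. So $\ell(z,w)$ is determined by the path $F_t(z)-F_t(w)$, $|t|\le T$, and depends continuously on $z\in M_N$. As its values are discrete, the set
\[
E_{N,w}=\{z\in M_N:\ell(z,w)=\pi\}
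\]
is open and closed in $M_N$.

By Lemma \ref{lem:M}(c), we can choose $N$ such that $h(M_N)\supset[h(w),h(w)+1]$. Then \eqref{eq:order} gives
\[
h(w)=\inf h(E_{N,w}).
\]
A compact metric space has only countably many subsets that are both open and closed, since each is a finite union of members of a countable base. Therefore $h(W)$ is countable.

Consequently $h$ is constant on some Borel set $E\subset W\cap[0,1)^2$ of positive measure. By Poincar\'e recurrence there are $w\in E$, integers $n_j\to\infty$ and $m_j\in\Z^2$ with $F^{n_j}(w)-m_j\in E$. Comparing heights gives $n_j\beta-\lambda(m_j)=0$. So $m_j/n_j$ is a rational point of $L$, and $m_j/n_j\to\omega'$. But $L$ is not rational, so it contains at most one rational point. Hence $\omega'$ equals that point.
\end{proof}

\subsection{Edges that end at a corner}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
The endpoints of an edge are extreme points. So there are ergodic measures $\nu,\mu$ with $\rho(\nu)=\omega$ and $\rho(\mu)=\omega'$.

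Since $\omega$ is a corner, there are two non-parallel supporting lines $\{\lambda_j=\beta_j\}$, $j=1,2$, through it. By Theorem \ref{thm:lct}, both satisfy \eqref{eq:dev}. Let $h_1,h_2$ be the height functions given by Lemma \ref{lem:height}. For $\nu$-almost every $z$ and all $n$, we have $h_j(F^n(z))=h_j(z)+n\beta_j$. By \eqref{eq:h},
\[
|\lambda_j(F^n(z)-z-n\omega)|\le C\qquad(j=1,2).
\]
So the orbit of $z$ has bounded mean motion with vector $\omega$. Theorem \ref{thm:bmm}, applied to the line through the edge, shows that $\omega'$ is rational.
\end{proof}

\section{Results on polygons}\label{sec:poly}

In Theorem \ref{thm:main}, each of (ii) and (iii) implies (i). Every vertex of a polygon is a corner, so Theorem \ref{thm:edge} shows that (i) implies (iv). It remains to deduce (ii) and (iii) from (iv).

Let $P$ satisfy (iv). Denote its edges by $e_i$ and its vertices by $v_i=e_i\cap e_{i+1}$, with cyclic indices. We write points of $\R^3$ as $(z,t)\in\R^2\times\R$. Choose linear forms $\sigma_i$ on $\R^3$, vanishing on $e_i\times\{1\}$, such that
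\[
P=\{\omega:\sigma_i(\omega,1)\le0\text{ for all }i\}.
\]
We call a non-empty closed set $A\subset\R$ \emph{thin} if it is $\Z$-periodic and there is $C$ such that, for all small $r>0$:
\begin{enumerate}
\item[(T1)] $N_r(A)\cap[0,1]$ has measure at most $Cr\log^2(1/r)$;
\item[(T2)] every interval of length $Cr\log(1/r)$ contains a point at distance at least $r$ from $A$.
\end{enumerate}
For instance, $\Z$ is thin.

\begin{lemma}\label{lem:fol}
After multiplying $\sigma_i$ by a positive constant, the following holds. For every $\eps>0$ there are a $C^1$ one-form $\theta_i$ on $\T^3$, a $C^1$ function $k_i:\R^3\to\R$ and a thin set $A_i$ such that:
\begin{enumerate}
\item[(a)] $|\theta_i-\sigma_i|<\eps$ everywhere, and $\theta_i(v,1)=0$ for every rational endpoint $v$ of $e_i$;
\item[(b)] at each point $dk_i$ is a positive multiple of $\theta_i$, and $k_i-\sigma_i$ is bounded;
\item[(c)] the set $\Lambda_i=k_i^{-1}(A_i)$ is $\Z^3$-periodic.
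\end{enumerate}
If $e_i$ lies on a rational line, then $\theta_i=\sigma_i$.
\end{lemma}

\begin{proof}
If the line is rational, scale $\sigma_i$ to have integer coefficients. Take $\theta_i=\sigma_i$, $k_i=\sigma_i$ and $A_i=\Z$.

Otherwise $e_i$ has exactly one rational endpoint $v$. Let $x,s$ be a basis of the lattice of integer linear forms on $\R^3$ that vanish on $(v,1)$. After scaling $\sigma_i$ and possibly changing the sign of $x$, we have $\sigma_i=x-\alpha s$ with $\alpha$ irrational.

Lemma \ref{lem:denjoy} gives a $C^1$ lift $g$ of a circle diffeomorphism, with translation number $\alpha$ and an invariant thin set $A_i$, such that $g-\id-\alpha$ is as small as we wish. Fix a smooth function $\chi:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. Put
\[
g_s(\xi)=\xi+s\alpha+\chi(s)\bigl(g(\xi)-\xi-\alpha\bigr)\qquad(0\le s\le1),
\]
and extend by $g_{s+1}=g_s\circ g$. Each $g_s$ is an increasing $C^1$ diffeomorphism of $\R$. The graphs $x=g_s(\xi)$ foliate the $(x,s)$-plane. Their slope is the $\Z^2$-periodic $C^1$ function given, for $0\le s\le1$, by
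\[
a(x,s)=\alpha+\chi'(s)\,(g-\id-\alpha)\bigl(g_s^{-1}(x)\bigr).
\]
Set $\theta_i=dx-a(x,s)\,ds$ and $k_i=g_s^{-1}(x)$.

Property (a) holds when $g-\id-\alpha$ is small enough. We have $dk_i=(\partial_xk_i)\,\theta_i$ with $\partial_xk_i>0$, and $|g^n(\xi)-\xi-n\alpha|<1$ for all $n\in\Z$. This gives (b). Adding $1$ to $x$ replaces $k_i$ by $k_i+1$, and adding $1$ to $s$ replaces it by $g^{-1}\circ k_i$. This gives (c).
\end{proof}

\subsection{Diffeomorphism case}\label{sec:diffeo}

\begin{proof}[Proof that \textup{(iv)} implies \textup{(ii)}]
Fix a closed disk $D$ in the interior of $P$. Take $\eps$ so small that any one-forms $\theta_j$ within $\eps$ of the $\sigma_j$ have the following properties at every point:
\begin{itemize}
\item there is a unique vector $X_i$ with $t$-component $1$ such that $\theta_i(X_i)=\theta_{i+1}(X_i)=0$;
\item $\theta_j(X_i)<0$ for $j\ne i,i+1$;
\item $\theta_j(\omega,1)<0$ for all $j$ and all $\omega\in D$.
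\end{itemize}
Apply Lemma \ref{lem:fol} with this $\eps$.

We now choose one compact set $M_i\subset\T^3$ for each vertex. Let all the vectors $u_i,u_i'$ be independent and uniformly distributed in $\T^3$. If $v_i$ is irrational, put
\[
M_i=(\Lambda_i+u_i)\cap(\Lambda_{i+1}+u_i').
\]
If $v_i$ is rational, put $M_i=\Gamma_i+u_i$, where $\Gamma_i$ is the closed curve obtained by projecting the line $\R(v_i,1)$.

These sets are almost surely pairwise disjoint. Indeed, let $S_1,\dots,S_k$ be compact sets in $\T^3$, translated independently and uniformly. If the translates have a common point, then the intersection of their $r$-neighborhoods contains a ball of radius $r$. The expected volume of this intersection is $\prod_j\vol N_r(S_j)$. So the probability of a common point is
\[
\ll r^{-3}\prod_{j}\vol N_r(S_j).
\]
By (T1), $\vol N_r(\Lambda_j)\ll r\log^2(1/r)$, while $\vol N_r(\Gamma_j)\ll r^2$. For $i\ne j$, the probability that $M_i$ meets $M_j$ is therefore $\ll r\log^8(1/r)$ for all small $r$, and so it is zero. Fix translations for which the $M_i$ are disjoint.

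An edge $e_j$ that is not on a rational line has exactly one irrational endpoint. Hence only one translate of $\Lambda_j$ has been used, and we translate $\theta_j$ and $k_j$ along with it. This is where (iv) matters. For an edge on a rational line, $\theta_j$ is constant, and every translate of $\Lambda_j$ is a union of level sets of $k_j$. Properties (a) and (b) of Lemma \ref{lem:fol} are preserved.

Let $X_i$ be the $C^1$ vector fields defined by the resulting forms. Their trajectories preserve $k_i$ and $k_{i+1}$, and $X_i=(v_i,1)$ if $v_i$ is rational. So $M_i$ is invariant under $X_i$. It is also non-empty. For an irrational vertex this holds because the restriction of $(k_i,k_{i+1})$ to $\{t=0\}$ is at bounded distance from a linear isomorphism, and is therefore onto $\R^2$.

Take a smooth partition of unity $(\chi_i)$ on $\T^3$ with $\chi_i=1$ near $M_i$, and put
\[
V=\sum_i\chi_iX_i .
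\]
This is a $C^1$ vector field with $t$-component $1$, and $\theta_j(V)\le0$ for all $j$. Define $F$ by requiring that the lifted flow carry $(z,0)$ to $(F(z),1)$. Then $F$ lifts a $C^1$ diffeomorphism of $\T^2$ isotopic to the identity.

Every $k_j$ is non-increasing along the flow. By Lemma \ref{lem:fol}(b), $\sigma_j(F^n(z)-z,n)$ is bounded above, uniformly in $z$ and $n\ge0$. Hence $\rho(F)\subset P$. If $(z,0)\in M_i$, then $k_i$ and $k_{i+1}$ are constant along its trajectory, so $z$ has vector $v_i$. By convexity, $\rho(F)=P$.
\end{proof}

\subsection{Area-preserving case}

We keep the objects just constructed and change $V$ away from the sets $M_i$. Let $\Omega=\T^3\setminus\bigcup_iM_i$, let $d(p)$ be the distance from $p$ to $\bigcup_iM_i$, and put $\psi(r)=r\log(1/r)$. Given $K>0$, a vector $Y$ at $p\in\Omega$ is \emph{$K$-admissible} if its $t$-component is $1$ and
\begin{equation}\label{eq:adm}
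\theta_j(Y)<0\ \text{ for all }j,\qquad |Y-V(p)|<K\psi(d(p)).
\end{equation}
These conditions are convex in $Y$ and open in $(p,Y)$. A piecewise $C^1$ path in $\Omega$ is $K$-admissible if all its one-sided velocities are.

\begin{lemma}\label{lem:loops}
For $K$ large, every point of $\Omega$ lies on a closed $K$-admissible path.
\end{lemma}

\begin{proof}
Near $M_i$ we use the local $C^1$ coordinates $(x,y,t)=(k_i,k_{i+1},t)$. Finitely many such charts suffice, so all constants below are uniform. In a chart, $V=\partial_t$ and $M_i=\{x\in A,\ y\in A'\}$, where $A$ and $A'$ are single points or translates of thin sets. Thus
\[
d\asymp\max\{\dist(x,A),\dist(y,A')\}.
\]

We first escape from the sets $M_i$. Let $p=(x,y,t)\in\Omega$, and suppose that the above maximum $r$ is small. By symmetry, assume $r=\dist(y,A')$. Let $C_1$ be a large constant. By (T2) there is $x'<x$ with
\[
x-x'\ll\psi(r),\qquad \dist(x',A)\ge C_1r .
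\]
Move linearly in the chart from $p$ to $(x',\,y-r/2,\,t+\tau)$, where $\tau>0$ is fixed and small. Along this path $d\gg r$, and the velocity differs from $V$ by $\ll\psi(r)$. The forms $\theta_i$ and $\theta_{i+1}$ are negative on the velocity, since $x$ and $y$ decrease. The other forms are negative on it because they are negative on $X_i$. So the path is $K$-admissible for all $K\ge K_0$, with $K_0$ independent of $p$. If $C_1$ is large enough, $d$ is at least $2d(p)$ at the endpoint.

Iterating, we find $d_0>0$ such that every point of $\Omega$ is joined to the compact set $B=\{d\ge d_0\}$ by a $K_0$-admissible path. The same argument in reversed time, with $x$ and $y$ increasing, joins $B$ to every point of $\Omega$.

Next let $p,q\in B$. They have lifts joined by a segment $S$ whose direction is $(\omega,1)$ for some $\omega$ in the interior of $D$. By (T1), each $M_i$ has box dimension $1$. So $M_i-S$ has measure zero, and almost every translate of $S$ lies in $\Omega$. Remove short end pieces from $S$, translate the rest by a much smaller generic vector, and reconnect it to $p$ and $q$. This gives a polygonal path in $\Omega$ with velocities in $D\times\{1\}$. It is $K$-admissible for large $K$, and it remains so when its endpoints are moved slightly. By compactness, one $K\ge K_0$ works for all $p,q\in B$. Concatenating the three kinds of paths proves the lemma.
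\end{proof}

\begin{proof}[Proof that \textup{(iv)} implies \textup{(iii)}]
Fix $K$ as in Lemma \ref{lem:loops}. For a closed admissible path $\gamma$, put
\[
Y_\gamma(q)=\int\eta(q-\gamma(t))\,\dot\gamma(t)\,dt ,
\]
where $\eta\ge0$ is a smooth bump function with $\eta(0)>0$. The field $Y_\gamma$ is smooth, and it is divergence-free because $\gamma$ is closed. If the support of $\eta$ is small enough, then $Y_\gamma$ is supported in $\Omega$ and each of its non-zero values is a positive multiple of an admissible vector. It does not vanish on $\gamma$.

Choose countably many such fields whose non-vanishing sets cover $\Omega$, and add them with rapidly decreasing positive weights. The sum is a smooth divergence-free field $Y$ on $\T^3$. Its $t$-component $b$ is positive exactly on $\Omega$. Put $V'=Y/b$ on $\Omega$ and $V'=V$ on $\bigcup_iM_i$. On $\Omega$, the field $V'$ is smooth and satisfies the non-strict form of \eqref{eq:adm}.

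We check that $V'$ generates a continuous flow. The set $\bigcup_iM_i$ is invariant under the Lipschitz field $V$, and $|V'-V|\le K\psi(d)$. So along a trajectory of $V'$ in $\Omega$ we have $|\dot d|\ll\psi(d)$ almost everywhere. Since $\int_0 dr/\psi(r)=\infty$, such a trajectory never reaches $\bigcup_iM_i$. Moreover, if its initial point tends to $p\in M_i$, then $d$ tends to $0$ along it, uniformly on bounded time intervals. By Gronwall's inequality it then converges to the $V$-trajectory of $p$. Hence the trajectories of $V'$ in $\Omega$ and those of $V$ in $\bigcup_iM_i$ form a continuous flow on $\T^3$.

The functions $k_j$ are still non-increasing along this flow, and the dynamics on each $M_i$ is unchanged. As in Section \ref{sec:diffeo}, the return map to $\{t=0\}$ has rotation set $P$. Since $bV'$ is divergence-free, the return map preserves the finite measure $b(z,0)\,dz$. This measure has no atoms. It has full support, because each $M_i\cap\{t=0\}$ is nowhere dense.

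By the Oxtoby--Ulam theorem \cite{OU41}, a non-atomic probability measure of full support on $\T^2$ is carried to Lebesgue measure by a homeomorphism. After composing with a linear automorphism, we may assume that this homeomorphism is isotopic to the identity. Conjugating by it gives an area-preserving homeomorphism with rotation set $P$. This completes the proof of Theorem \ref{thm:main}.
\end{proof}

\appendix

\section{Denjoy maps with thin minimal sets}

\begin{lemma}\label{lem:denjoy}
Let $\alpha$ be irrational and $\eps>0$. There is an increasing $C^1$ diffeomorphism $g$ of $\R$ that commutes with the unit translation, has translation number $\alpha$, satisfies $|g-\id-\alpha|<\eps$, and leaves a thin set invariant.
\end{lemma}

\begin{proof}
For small $\kappa>0$, let
\[
l_n=c_\kappa\exp\bigl(-\kappa\sqrt{|n|}\bigr)\qquad(n\in\Z),
\]
where $c_\kappa$ is chosen so that $\sum_nl_n=1$. Then $l_{n+1}/l_n\to1$ as $|n|\to\infty$. Denjoy's construction (see \cite[Section 12.2]{KH95}) replaces each point $n\alpha$ of the circle by an interval of length $l_n$. It yields a $C^1$ diffeomorphism with rotation number $\alpha$ and an invariant Cantor set of measure zero, whose gaps are these intervals. Let $g$ and $A$ be the lifts.

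Let $\Pi:\R\to\R$ be the monotone map that collapses the gaps, so that $\Pi\circ g=\Pi+\alpha$. We choose the origin so that $\Pi(0)=0$. On the circle, $\Pi$ carries Lebesgue measure to $\nu_\kappa=\sum_nl_n\delta_{n\alpha}$. As $\kappa\to0$, we have $\sum_n|l_{n+1}-l_n|=2c_\kappa\to0$. So every weak limit of $\nu_\kappa$ is invariant under the rotation by $\alpha$, and is therefore Lebesgue measure. It follows that $\Pi\to\id$ uniformly. Hence $|g-\id-\alpha|<\eps$ for small $\kappa$.

Fix such a $\kappa$. For small $r$, summation gives
\[
\#\{n:l_n\ge2r\}\ll\log^2(1/r),\qquad \sum_{l_n<2r}l_n\ll r\log(1/r).
\]
The measure of $N_r(A)\cap[0,1]$ is $\sum_n\min\{l_n,2r\}$, which gives (T1).

Now let $I\subset N_r(A)$ be an interval of length at most $1$. The gaps contained in $I$ have length less than $2r$. At most two other gaps meet $I$, each in length at most $2r$. So $|I|\le4r+\sum_{l_n<2r}l_n\ll r\log(1/r)$, which gives (T2).
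\end{proof}

\begin{thebibliography}{CWZ26}

\bibitem[AZ15]{AZ15} S. Addas-Zanata, \emph{Uniform bounds for diffeomorphisms of the torus and a conjecture of Boyland}, J. Lond. Math. Soc. (2) \textbf{91} (2015), 537--553.

\bibitem[BCH16]{BCH16} P. Boyland, A. de Carvalho and T. Hall, \emph{New rotation sets in a family of torus homeomorphisms}, Invent. Math. \textbf{204} (2016), 895--937.

\bibitem[CWZ26]{CWZ26} Y. Chang, J. Wang and J. Zhou, \emph{Quantitative rigidity of pseudo-rotations on the two-torus and Sarnak's conjecture}, arXiv:2608.26976.

\bibitem[FM90]{FM90} J. Franks and M. Misiurewicz, \emph{Rotation sets of toral flows}, Proc. Amer. Math. Soc. \textbf{109} (1990), 243--249.

\bibitem[GH55]{GH55} W. H. Gottschalk and G. A. Hedlund, \emph{Topological dynamics}, Amer. Math. Soc. Colloq. Publ. 36, 1955.

\bibitem[J\"a09]{Ja09} T. J\"ager, \emph{Linearization of conservative toral homeomorphisms}, Invent. Math. \textbf{176} (2009), 601--616.

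\bibitem[KH95]{KH95} A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem[KPS]{KPS} A. Koropecki, A. Passeggi and M. Sambarino, \emph{The Franks--Misiurewicz conjecture for extensions of irrational rotations}, arXiv:1611.05498.

\bibitem[Kw92]{Kw92} J. Kwapisz, \emph{Every convex polygon with rational vertices is a rotation set}, Ergodic Theory Dynam. Systems \textbf{12} (1992), 333--339.

\bibitem[Kw95]{Kw95} J. Kwapisz, \emph{A toral diffeomorphism with a nonpolygonal rotation set}, Nonlinearity \textbf{8} (1995), 461--476.

\bibitem[LCT18]{LCT18} P. Le Calvez and F. A. Tal, \emph{Forcing theory for transverse trajectories of surface homeomorphisms}, Invent. Math. \textbf{212} (2018), 619--729; arXiv:1503.09127.

\bibitem[MZ89]{MZ89} M. Misiurewicz and K. Ziemian, \emph{Rotation sets for maps of tori}, J. Lond. Math. Soc. (2) \textbf{40} (1989), 490--506.

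\bibitem[OU41]{OU41} J. C. Oxtoby and S. M. Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. (2) \textbf{42} (1941), 874--920.

\bibitem[Pa14]{Pa14} A. Passeggi, \emph{Rational polygons as rotation sets of generic homeomorphisms of the two torus}, J. Lond. Math. Soc. (2) \textbf{89} (2014), 235--254.

\bibitem[Su76]{Su76} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976), 225--255.

\bibitem[WZ18]{WZ18} J. Wang and Z. Zhang, \emph{The rigidity of pseudo-rotations on the two-torus and a question of Norton--Sullivan}, Geom. Funct. Anal. \textbf{28} (2018), 1487--1516.

\end{thebibliography}

\end{document}
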